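\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\g}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\db}{\bar\partial}
\newcommand{\bg}{{\boldsymbol\gamma}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title[Ergodicity for punctured spheres]{Ergodicity on Compact Character Varieties of Punctured Spheres with Arbitrary Boundary Classes}
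\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider Goldman's ergodicity conjecture for a punctured sphere, a compact simply connected simple Lie group $G$, and arbitrary boundary classes that admit a representation with finite centralizer. We prove that the pure mapping class group is ergodic and weakly mixing whenever the character variety has dimension at least $2\dim G$. This holds as soon as $2h+2$ classes are noncentral, where $h$ is the Coxeter number, and thirteen noncentral classes suffice for every exceptional group. In all dimensions, we show that the action is ergodic if and only if the spectra of simple closed curves give local coordinates at one point.
\end{abstract}
\maketitle

\section{Introduction}

Goldman conjectured that the mapping class group of a surface acts ergodically on the relative character varieties of every compact connected Lie group \cite[Conjecture 1.3]{Go97}. For spheres and groups of rank at least two, the statement needs a hypothesis, because it fails with three punctures \cite{GX}. This leaves two questions. Does the conjecture hold for every group, with no restriction on the individual boundary classes, once the character variety is large? For a given choice of classes, what decides whether it holds?

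We answer the first question with the bound $2\dim G$, which is the dimension of the character variety of a closed surface of genus two. We answer the second by a rank condition at a single point. Both answers start from the spectral torus that Ma and Zhang use on the orbit-type strata of the spin Calogero--Moser--Sutherland system \cite{MZ}. Here the same torus shows that a failure of ergodicity always produces an invariant semialgebraic hypersurface.

\subsection{The model and the spectral torus}
Let $G$ be a compact, connected, simply connected Lie group with Lie algebra $\g$. Write $(\cdot,\cdot)$ for minus the Killing form and for its complex bilinear extension. Let $D=\{p_1,\dots,p_b\}\subset S^2$ with $b\ge4$, put $\Sigma=S^2\setminus D$, and let $\Gamma$ be the pure mapping class group of $\Sigma$. It is generated by Dehn twists. For conjugacy classes $\cC_1,\dots,\cC_b\subset G$, put
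\[
\mathcal M=\{(A_1,\dots,A_b)\in\cC_1\times\dots\times\cC_b: A_1\cdots A_b=1\}/G .
\]
Its points are classes of representations $\rho$ of $\pi_1(\Sigma)$. We assume throughout that
\begin{equation}\tag{I}\label{hyp}
\text{some representation in $\mathcal M$ has finite centralizer.}
\end{equation}
If \eqref{hyp} fails, every representation lies in a proper Levi subgroup, and the question concerns that subgroup.

The space $\mathcal M$ is connected \cite[Theorem 7.2]{AMM}, so it has one orbit-type stratum $M$ that is open, dense and connected \cite{SL}. This stratum is a real-analytic symplectic manifold of dimension
\begin{equation}\label{eq:dim}
2d=\sum_j\dim\cC_j-2\dim G .
\end{equation}
Ergodicity refers to its symplectic measure. Invariant polynomials embed $M$ in a Euclidean space as a semialgebraic analytic submanifold.

A simple closed curve $\gamma$ cuts $\Sigma$ in two. Choose and number the generators so that the first $l$ lie on one side, and put $x=\rho(\gamma)=A_1\cdots A_l$. The centralizer $G_x$ is connected. For $t\in G_x$, set
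\[
t*\rho=(tA_1t^{-1},\dots,tA_lt^{-1},A_{l+1},\dots,A_b).
\]
The Dehn twist $\tau_\gamma$ sends $\rho$ to $x^{\pm1}*\rho$. The \emph{spectral torus} $T_x$ is the identity component of the center of $G_x$. For $\mathrm{SU}(n)$ its elements have the form $\sum_it_iE_i(x)$, where the $E_i(x)$ are the eigenprojections. The centralizer of $\rho$ lies in $G_x$ and so commutes with $T_x$. Hence $T_x*\rho\subset M$ for $\rho\in M$.

\subsection{Main results}
\begin{theorem}\label{thm:main}
Let $G$ be simple, and let $\cC_1,\dots,\cC_b$ be arbitrary classes satisfying \eqref{hyp} and
\begin{equation}\label{eq:bound}
\sum_j\dim\cC_j\ge4\dim G,\qquad\text{equivalently}\qquad \dim M\ge2\dim G .
\end{equation}
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The group $\Gamma$ acts ergodically on $M$. So does every subgroup that contains a nonzero power of each Dehn twist.
\item The diagonal action on any finite product of such spaces, for possibly different groups and classes, is ergodic. In particular, the action on $M$ is weakly mixing.
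\item Inequality \eqref{eq:bound} holds whenever at least $2h+2$ classes are noncentral, where $h$ is the Coxeter number. For exceptional $G$ it holds whenever at least $13$ classes are noncentral.
\end{enumerate}
\end{theorem}

The classes may be singular, of finite order, or on any wall of the alcove. For each $G$, the theorem leaves only finitely many possibilities for the list of centralizers of the noncentral classes. The next theorem applies to those cases as well.

\begin{theorem}\label{thm:criterion}
For arbitrary classes satisfying \eqref{hyp}, the following are equivalent.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item The group $\Gamma$ acts ergodically on $M$.
\item At some point of $M$, the differentials of the functions $\rho\mapsto f(\rho(\gamma))$ span the cotangent space. Here $f$ runs over polynomial class functions and $\gamma$ over simple closed curves.
\item Some $\Gamma$-orbit is dense in $M$.
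\end{enumerate}
\end{theorem}

The constant $4$ in \eqref{eq:bound} cannot be replaced, for all groups, by a constant smaller than $3$ (Section \ref{sec:examples}). We do not list the non-ergodic cases below the bound.

\subsection{Relation with earlier work}
Goldman proved his conjecture for groups locally isomorphic to products of $\mathrm{SU}(2)$ and $\mathrm U(1)$ \cite{Go97}. Pickrell and Xia treated all compact groups in genus at least two, and almost every boundary class on the one-holed torus \cite{PX1,PX2}. Goldman, Lawton and Xia treated every class on that torus for $\mathrm{SU}(3)$ \cite{GLX}. Banerjee extended the sewing method of Pickrell and Xia to monodromy groups of Lefschetz pencils \cite{Ban}. The published ergodicity theorems that we know for simple groups of higher rank all assume positive genus; see the survey \cite{CMS}.

The torus action and the formula for the rank of its moment map are the ideas we take from \cite[Lemma 3.4]{MZ}, where they are traced to Feh\'er and Fairon. On character varieties these flows are due to Goldman \cite{Go86}, and their comparison with Dehn twists is the method of \cite{GX,GLX}. That method needs the flows to be transitive on a connected set of full measure. Theorem \ref{thm:criterion} shows that one point is enough. The passage from small orbits to invariant rational functions is familiar from \cite{KPS,AC}.

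Section \ref{sec:hyper} is a version of the theorem of the fixed part. It uses Forni's variational formula for the Hodge norm \cite{Fo}, in the spirit of Filip \cite{Fi}. The pairing of Higgs fields that appears there, and its relation to generic global generation, were used by Landesman and Litt for finite orbits \cite{LL}. The flows in Section \ref{sec:integrals} are Hitchin's \cite{Hi}, and Lemma \ref{lem:nilpotent} is Laumon's argument \cite{La}. Linearizations of Lax flows at nodes of spectral curves were studied by Izosimov \cite{Iz}. We apply the Hodge estimate to the area of an invariant hypersurface, and then obtain a contradiction by moving such a node.

\subsection{Organization of the paper}
Section \ref{sec:model} sets up the Hodge theory and holomorphic charts. Section \ref{sec:torus} produces invariant semialgebraic sets, and Section \ref{sec:hyper} studies their boundaries. Sections \ref{sec:integrals} and \ref{sec:criterion} prove the two theorems. Section \ref{sec:examples} gives examples and an obstruction.

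\section{Hodge theory and holomorphic charts}\label{sec:model}

We describe the tangent spaces of $M$, the complex coordinates attached to a complex structure on the sphere, and the quadratic Hamiltonians.

\subsection{Tangent spaces and Higgs fields}
Let $V$ be the flat bundle with fiber $\g$ attached to $\rho\in M$. Then $T_\rho M$ is the image $H_\rho$ of $H^1_c(\Sigma,V)$ in $H^1(\Sigma,V)$, and the symplectic form is $\omega(\alpha,\beta)=\int(\alpha\wedge\beta)$ \cite{GHJW}.

A \emph{marking} is a complex structure on $S^2$, taken up to isotopy fixing $D$. We use the following standard facts for a given marking \cite{Zu,TZ}. The square-integrable $V$-valued one-forms split orthogonally into the harmonic forms, the closure of $dC_c^\infty$, and the Hodge star of that closure. The harmonic forms represent $H_\rho$. The \emph{Hodge norm} $\|c\|$ is therefore the infimum of the $L^2$ norms of the compactly supported closed forms in the class $c$. Moreover,
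\[
H_\rho\otimes\C=H^{1,0}\o'H^{0,1},
\]
where $\o'$ denotes the direct sum $\oplus$ and $H^{1,0}$ consists of the square-integrable holomorphic $V_\C$-valued one-forms. We call these \emph{Higgs fields}. The Hodge metric is compatible with $\omega$, so its volume form is the symplectic measure for every marking.

Let $\eta\in\g_x$. The velocity $X_\eta$ of $\exp(s\eta)*\rho$ is represented by $\eta\,d\chi$, where $\chi$ goes from $0$ to $1$ across an annulus around $\gamma$. Consequently
\begin{equation}\label{eq:twist}
\omega(X_\eta,v)=\pm\bigl(\eta,\,x^{-1}\partial_vx\bigr),\qquad \inf_{\text{markings}}\|X_\eta\|=0 .
\end{equation}
For the second identity, let the modulus of the annulus tend to infinity.

Fix a marking and identify $S^2$ with $\PP$. Let $\cP$ be the sheaf of holomorphic sections of $V_\C$ that are bounded near $D$. Let $\cS$ be the sheaf of holomorphic $V_\C$-valued one-forms that are square-integrable near $D$. Choose a local coordinate $z$ at a puncture and a basis of multivalued flat eigenvectors $v$ of the local monodromy. Then $\cP$ has a basis $z^av$ with $0\le a<1$, and $\cS$ has a basis $z^{a-1}v\,dz$ with $0<a\le1$.

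Thus $\cP$ and $\cS$ are vector bundles on $\PP$ of rank $\dim G$, and
\[
[\cP,\cP]\subset\cP,\qquad[\cP,\cS]\subset\cS,\qquad\nabla\cP\subset\cS,\qquad\cS=\cP^\vee\otimes K .
\]
A global section of $\cP$ has bounded subharmonic norm, so it is flat, and it vanishes by \eqref{hyp}. Hence
\begin{equation}\label{eq:cohom}
H^0(\cP)=H^1(\cS)=0,\qquad H^0(\cS)=H^{1,0}=H^1(\cP)^*,\qquad h^0(\cS)=d .
\end{equation}

\subsection{Holomorphic charts}
Fix $\rho_0\in M$, with flat connection $\nabla_0$ and bundles $\cP,\cS$. A $\cP$-valued $(0,1)$-form $a$ defines new holomorphic bundles $\cP_a,\cS_a$ through the operator $\db_a=\db+\ad a$. A smooth section $u$ of $\cP$ acts on such forms by
\[
a^u=e^{-\ad u}a+\frac{1-e^{-\ad u}}{\ad u}\,\db u,
\]
and $e^{-\ad u}$ identifies the bundles of $a$ with those of $a^u$. Choose forms $\beta_1,\dots,\beta_d$, compactly supported in $\Sigma$, that represent a basis of $H^1(\cP)$.

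\begin{lemma}\label{lem:chart}
For each $a$ that is small in a H\"older norm, there is a unique small pair $(u,q)$, with $q\in\C^d$, such that $a^u=\sum_iq_i\beta_i$. The pair depends holomorphically on $a$. The same holds, with holomorphic dependence on $t$, when the marking varies through a small holomorphic family of Beltrami differentials $\mu_t$ with fixed compact support in $\Sigma$.
\end{lemma}
\begin{proof}
The derivative of $(u,q)\mapsto a^u-\sum q_i\beta_i$ at the origin is $\db u-\sum q_i\beta_i$. By \eqref{eq:cohom} it is an isomorphism of H\"older spaces, so the holomorphic implicit function theorem applies. With parameters, replace $\db$ by $\db-\mu_t\partial$.
\end{proof}

Let $X$ be a small complexification of a neighborhood of $\rho_0$ in $M$. We realize it as a slice in the space of tuples with product $1$ in the complexified classes. Since the classes are fixed, a partition of unity gives flat connections $\nabla_0+\alpha(\rho)$ with monodromy $\rho\in X$. Here $\alpha(\rho)$ is holomorphic in $\rho$, real for $\rho\in M$, and supported in a fixed compact subset of $\Sigma$.

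Applying Lemma \ref{lem:chart} to the $(0,1)$-part of $\alpha(\rho)$ gives a holomorphic map $q:X\to\C^d$. At a point of $M$ its differential is the projection to $H^1(\cP)\cong H^{0,1}$, with kernel $H^{1,0}$. So $q$ identifies a neighborhood of $\rho_0$ in $M$ with a ball $\cB\subset\C^d$, which we call a \emph{chart}. Over it we have holomorphic families $\cP_q,\cS_q$, isomorphic to the bundles of the corresponding unitary representations, and $T_q^*\cB=H^0(\cS_q)$.

\subsection{Quadratic Hamiltonians}\label{subsec:ham}
The pairs $(a,\theta)$ with $a$ small and $\theta\in H^0(\cS_a)$ map to $T^*\cB$ by Lemma \ref{lem:chart}. Tangent vectors to $T^*\cB$ are the solutions $(\delta a,\delta\theta)$ of the linearized equation, modulo the \emph{gauge vectors} $(\db_av,[\theta,v])$. The canonical one-form pulls back to $\int(\theta,\delta a)$.

For a Beltrami differential $\mu$ with compact support in $\Sigma$, put $H_\mu=\frac12\int\mu\,(\theta,\theta)$. Since $[\mu\theta,\theta]=0$, the formula
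\begin{equation}\label{eq:flow}
(\delta a,\delta\theta)=(\mu\theta,0)
\end{equation}
defines a vector field on the space of pairs. Its contraction with the canonical two-form is $-dH_\mu$. It therefore projects to the Hamiltonian vector field of $H_\mu$ on $T^*\cB$.

\section{The spectral torus and invariant sets}\label{sec:torus}

We first compare a Dehn twist with its spectral torus. We then use the torus to replace measurable invariant sets by semialgebraic ones. The facts about semialgebraic sets that we use are in \cite{BCR}.

Fix $\gamma$, and let $\xi(\rho)$ be the point of the closed alcove for which $x=\rho(\gamma)$ is conjugate to $\exp\xi(\rho)$. Let $M_\gamma$ be the set of points near which $\xi$ stays in a single open face. It is open and semialgebraic, and its complement is nowhere dense and hence null.

\begin{lemma}\label{lem:torus}
\begin{enumerate}[label=\textnormal{(\arabic*)}]
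\item For every $\rho\in M_\gamma$, the point $\tau_\gamma\rho$ lies in $T_x*\rho$.
\item A measurable function invariant under a nonzero power of $\tau_\gamma$ is almost everywhere constant on almost every orbit $T_x*\rho$. In particular, it is invariant under $\tau_\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The face of $\xi$ is locally constant. So the projection of $x^{-1}\partial_vx$ to $\g_x$ lies in $\mathfrak t_x$ for every tangent vector $v$. By \eqref{eq:twist}, $X_\eta=0$ for all $\eta\in\g_x$ orthogonal to $\mathfrak t_x$.

Let $K_1,K_2\subset G_x$ be the centralizers of $(A_1,\dots,A_l)$ and $(A_{l+1},\dots,A_b)$. The equation $X_\eta=0$ says that twisting by $\eta$ is an infinitesimal conjugation, that is, $\eta\in\mathfrak k_1+\mathfrak k_2$. Thus $\g_x=\mathfrak k_1+\mathfrak k_2+\mathfrak t_x$. The set $K_2T_xK_1$ is an orbit of a compact group, so it is both open and closed in the connected group $G_x$. Write $x^{\pm1}=k_2tk_1$. Then $x^{\pm1}*\rho$ is conjugate, by $k_2$, to $t*\rho$.

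(2) On a component $W$ of $M_\gamma$, all the tori $T_x$ are identified with one torus $T$, which acts on $W$. By \eqref{eq:twist} the action is Hamiltonian, and its moment map is the projection of $\xi$ to $\mathfrak t$. Let $S\subset T$ be the principal stabilizer. It acts trivially on $W$. At each principal point the image of $d\xi$ is the orthogonal complement of $\mathrm{Lie}(S)$ in $\mathfrak t$, as in the rank formula of \cite{MZ}.

Let $m$ be any nonzero multiple of the number of components of the center of $G_x$. Then $x^m\in T$, and $\rho\mapsto x^m$ is a submersion from the principal points to $T/S$. So for almost every $\rho$, the element $x^m$ generates a dense subgroup of $T/S$. The map $\tau_\gamma^{\pm m}$ acts on the orbit $T/S$ as translation by this element, which is ergodic. This proves the first assertion. The second follows from (1).
\end{proof}

Let $f_1,\dots,f_r$ generate the real polynomial class functions. By the slice theorem and Schwarz's theorem \cite{Sc}, their gradients span $\mathfrak t_x$ at every $x\in G$. Their Hamiltonian flows combine to an analytic, measure-preserving action of $\R^r$,
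\[
\Phi_\gamma(c,\rho)=\exp\Bigl(\sum_ic_i\nabla f_i(x)\Bigr)*\rho ,
\]
whose orbits are the sets $T_x*\rho$. By Lemma \ref{lem:torus}, each $\Phi_\gamma(c,\cdot)$ preserves every $\Gamma$-invariant function almost everywhere.

For a finite list $\bg$ of curves, let $\Phi_\bg(c,\rho)$ be the composite of their flows, with independent parameters. Let $O_\bg(\rho)$ be the image of $\Phi_\bg(\cdot,\rho)$. There are finitely many conjugacy classes of centralizers, so the condition $t\in T_x$ is semialgebraic. Hence the relation $\rho'\in O_\bg(\rho)$ is semialgebraic, although the flows are not. Let $k$ be the largest rank of $\partial_c\Phi_\bg$ over all $\bg$, $c$ and $\rho$.

\begin{proposition}\label{prop:semialg}
If $k<2d$, then $\Gamma$ is not ergodic. If $\Gamma$ is not ergodic, then there is a semialgebraic set $U\subset M$, invariant up to null sets, such that $U$ and $M\setminus U$ both have positive measure.
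\end{proposition}
\begin{proof}
Suppose $k<2d$. Each $O_\bg(\rho)$ is semialgebraic of dimension at most $k$. It is the image of a connected analytic manifold, so its Zariski closure is irreducible. Concatenating two lists gives a set that contains both of theirs. A closure of largest dimension therefore contains every $O_\bg(\rho)$. By Lemma \ref{lem:torus}(1), it contains $\Gamma\rho$ for all $\rho$ in the conull invariant set $\bigcap_\gamma M_\gamma$. So almost every orbit is annihilated by a nonzero polynomial function on $M$.

Let $P_e$ be the space of functions on $M$ given by polynomials of degree at most $e$. Let $I_e(\rho)\subset P_e$ consist of those that vanish on $\Gamma\rho$. Choose $e$ so that $I_e\ne0$ on a set of positive measure, and let $n$ be the largest codimension of $I_e(\rho)$. For suitable $g_1,\dots,g_n\in\Gamma$, the evaluations at $g_1\rho,\dots,g_n\rho$ are independent off a proper analytic subset of $M$, and there they cut out $I_e(\rho)$.

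Thus $n<\dim P_e$, and $I_e$ is an invariant semialgebraic map from a conull set to a Grassmannian. It is not almost everywhere constant, since a nonzero analytic function cannot vanish almost everywhere. The preimage of a suitable ball is the required set $U$. This proves both assertions when $k<2d$.

Suppose $k=2d$, and choose $\bg$ attaining this rank. Let $M'$ be the set of $\rho$ such that $\partial_c\Phi_\bg(c,\rho)$ is onto for some $c$. It is open, and conull by analyticity. By Sard's theorem it is the set where $O_\bg(\rho)$ has interior, so it is semialgebraic.

Let $f$ be an invariant function. Then $f(\Phi_\bg(c,\rho))=f(\rho)$ for almost every $(c,\rho)$. The map $(c,\rho)\mapsto(\Phi_\bg(c,\rho),\rho)$ is a submersion wherever $\partial_c\Phi_\bg$ is onto. By Fubini's theorem, $f$ is almost everywhere constant near each point of $M'$, and hence on each of the finitely many components of $M'$. If $f$ is not constant, one of its level sets gives $U$.
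\end{proof}

\section{Invariant hypersurfaces}\label{sec:hyper}

We show that the area of the boundary of $U$ does not depend on the marking. This constrains its conormal at every point.

\begin{lemma}\label{lem:variation}
Let the marking vary through a holomorphic family of compactly supported Beltrami differentials $\mu_t$, with $\mu_0=0$. Then $H^{1,0}_t$ varies holomorphically. Suppose $t$ is a single variable, put $\mu=\partial_t\mu_t|_{t=0}$, and let $c=\varphi+\bar\varphi$ with $0\ne\varphi\in H_0^{1,0}$. Then $\log\|c\|_t$ is subharmonic. If its Laplacian vanishes at $t=0$, then $\int\mu\,(\varphi,\theta)=0$ for every Higgs field $\theta$.
\end{lemma}
\begin{proof}
Let $P$ be the projection of square-integrable $(0,1)$-forms to $H^{0,1}$. Let $B$ vanish on $H^{0,1}$ and send $\db u$ to $\partial u$ for $u\in C_c^\infty$. It extends to an operator of norm one, because $V$ is unitary.

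For $\theta\in H^{1,0}$, put $\alpha=(1-B\mu_t)^{-1}\theta$. The form $\alpha+\mu_t\alpha$ has type $(1,0)$ for the marking $t$. It differs from $\theta+P\mu_t\alpha$ by a limit of exact forms, so it is closed. Hence $H_t^{1,0}$ is the graph of
\[
R(t)=P\mu_t(1-B\mu_t)^{-1}:H^{1,0}\to H^{0,1}.
\]
This operator is holomorphic in $t$, and $R'(0)=P\mu$.

Let $J_t\theta=\overline{R(t)\theta}$. Since $H_t^{1,0}$ is isotropic, $\langle J_t\theta,\theta'\rangle$ is symmetric in $\theta$ and $\theta'$. The $(1,0)$-part of $c$ at $t$ is $\varphi_t+R(t)\varphi_t$, where $\varphi_t=(1+J_t)^{-1}\varphi$. Normalize $\|\varphi\|=1$. Then
\[
\tfrac12\|c\|_t^2=\|\varphi_t\|^2-\|J_t\varphi_t\|^2
=1-2\operatorname{Re}\langle J_t\varphi,\varphi\rangle+2\|J_t\varphi\|^2+O(|t|^3).
\]
Here $\operatorname{Re}\langle J_t\varphi,\varphi\rangle$ is the real part of a holomorphic function $\ell(t)$ with $|\ell'(0)|\le\|P\mu\varphi\|$. So at $t=0$,
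\[
\partial_t\partial_{\bar t}\log\|c\|_t^2=2\|P\mu\varphi\|^2-|\ell'(0)|^2\ge\|P\mu\varphi\|^2 .
\]
The same computation applies at every $t$. Finally, $P\mu\varphi=0$ is the stated orthogonality.
\end{proof}

\begin{proposition}\label{prop:hyper}
Suppose that $\Gamma$ is not ergodic. Then $M$ contains two disjoint nonempty invariant open sets. It also contains a nonempty smooth hypersurface $Z$ with the following property. For every marking and every $\rho\in Z$, let $\varphi+\bar\varphi$ be $\omega$-dual to a conormal of $Z$, with $\varphi\in H^{1,0}$. Then
\begin{equation}\label{eq:kernel}
(\varphi,\theta)\equiv0\qquad\text{for every Higgs field }\theta .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: the boundary.}
Take $U$ from Proposition \ref{prop:semialg}. Let $U_+$ be the set of points near which $U$ is conull, and $U_-$ the set of points near which it is null. These are disjoint, nonempty, invariant, open semialgebraic sets. The complement of their union is nowhere dense and separates $M$, so it has dimension $2d-1$. Let $Z$ be the union of the strata of this dimension in a semialgebraic stratification of the complement. Up to sets of smaller dimension, $Z$ is invariant.

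\emph{Step 2: finite area.}
A tangent vector to the space of tuples has the form $\delta A_j=\eta_jA_j-A_j\eta_j$. Since the classes are fixed, we can take $|\eta_j|\le C|\delta A_j|$. A fixed partition of unity turns the $\eta_j$ into a compactly supported closed form that represents the image vector in $H_\rho$. Its norm is at most $C'\sum|\eta_j|$, uniformly in $\rho$. So, for a fixed marking, the quotient map from tuples to $M$ has bounded derivative.

Choose a semialgebraic section of this map over $Z$. Its image is a bounded semialgebraic set of dimension $2d-1$, and has finite area by the Cauchy--Crofton formula. Thus $Z$ has finite area in the Hodge metric.

\emph{Step 3: constant area.}
Since $Z$ is invariant, its area depends only on the configuration of punctures in $\PP$. Fix all punctures except $p_j$, and let $A(\zeta)$ be the area when $p_j=\zeta$.

Locally, this motion is realized by the maps $z\mapsto z+t\chi(z)$, where the cutoff $\chi$ equals $1$ near $p_j$. Their Beltrami differentials are holomorphic in $t$ and compactly supported in $\Sigma$. The volume form of $M$ does not depend on $t$. Hence
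\[
A(t)=\int_Z\|c_\rho\|_t\,d\sigma(\rho),
\]
where $\sigma$ is the area measure at $t=0$ and $c_\rho$ is $\omega$-dual to the unit conormal at $t=0$. An integral of log-subharmonic functions is log-subharmonic. By Lemma \ref{lem:variation}, $\log A$ is subharmonic.

A $Q$-quasiconformal map changes the $L^2$ norm of a one-form by a factor of at most $\sqrt Q$, and so changes $A$ by at most the same factor. A radial stretch moves $\zeta$ from a fixed circle around another puncture to distance $\varepsilon$ from it, with $Q=O(\log(1/\varepsilon))$. So near each of the other punctures,
\[
\log A\le C+\tfrac12\log\log(1/\varepsilon).
\]
A subharmonic function with growth $o(\log(1/\varepsilon))$ extends subharmonically across a puncture. Therefore $\log A$ is subharmonic on $\PP$, and is constant.

\emph{Step 4: the conormal.}
The functions $t\mapsto\|c_\rho\|_t$ are subharmonic, are continuous in $\rho$, and have constant integral. Each of them is therefore harmonic. Since $\Delta e^u=e^u(\Delta u+|\nabla u|^2)$, the Laplacian of $\log\|c_\rho\|_t$ vanishes. Lemma \ref{lem:variation} gives $\int(\partial\chi/\partial\bar z)\,(\varphi,\theta)=0$.

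The quadratic differential $(\varphi,\theta)$ is integrable, so it has at most simple poles at $D$. By Stokes' theorem, the last identity says that it has no pole at $p_j$. This holds for every $j$, and $\PP$ carries no nonzero holomorphic quadratic differential. This proves \eqref{eq:kernel}.
\end{proof}

\section{First integrals of the quadratic Hamiltonians}\label{sec:integrals}

We turn the hypersurface into a holomorphic function on a chart that commutes with every $H_\mu$. We then show that no such function exists when $d\ge\dim G$.

\subsection{A holomorphic first integral}
\begin{lemma}\label{lem:integral}
If $\Gamma$ is not ergodic, then on an open subset of some chart there is a holomorphic function $F$, with $dF$ nowhere zero, such that
\begin{equation}\label{eq:F}
(dF(q),\theta)\equiv0\qquad\text{for all $q$ and all }\theta\in H^0(\cS_q).
\end{equation}
\end{lemma}
\begin{proof}
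Take a chart $\cB$ centered at a point of $Z$. For $w\in\Sigma$ and a holomorphic section $\theta$ of $T^*\cB$, the functional $\theta'\mapsto(\theta,\theta')(w)$ is a holomorphic vector field on $\cB$. At a point of $Z$, the complex tangent hyperplane of $Z$ is the kernel of the covector $\varphi$ in Proposition \ref{prop:hyper}. By \eqref{eq:kernel}, these vector fields and their complex multiples are tangent to $Z$. The same is then true of the Lie algebra that they generate.

This Lie algebra has rank less than $d$ along $Z$. The set where its rank is less than $d$ is complex analytic and contains a real hypersurface, so it is all of $\cB$. Near a point of largest rank, the theorem of Frobenius gives a first integral $F$ with $dF\ne0$. The vanishing of $dF$ on all the vector fields above is \eqref{eq:F}.
\end{proof}

\begin{lemma}\label{lem:nilpotent}
Let $\theta_q\in H^0(\cS_q)$ depend holomorphically on $q$ in an open subset of a chart. If $\theta_q$ is everywhere nilpotent for every $q$, then $\theta_q=0$.
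\end{lemma}
\begin{proof}
The exponents $a$ give a flag in the fiber of $\cP$ at each puncture. The map $\ad\theta_q:\cP_q\to\cP_q\otimes K(D)$ has residues that strictly raise these exponents, because $|z\theta_q|=O(|z|^\epsilon)$ for some $\epsilon>0$.

Pass to a smaller open set. We may then assume that the kernels $\mathcal K_i(q)$ of $(\ad\theta_q)^i$ form holomorphic families of subbundles, in constant relative position to the flags. Fix $q_0$ in this set. Two flags can be split simultaneously. So there is a smooth family $g_q$ of automorphisms of the smooth bundle $\cP$, with $g_{q_0}=1$, that are holomorphic near $D$, preserve the flags, and carry $\mathcal K_i(q_0)$ to $\mathcal K_i(q)$.

Differentiate in a direction $\beta=\sum\dot q_i\beta_i$, and write $\dot g$ for the derivative of $g_q$. Then $\ad\beta+\db\dot g$ preserves every $\mathcal K_i$, whereas $\ad\theta$ maps $\mathcal K_i$ into $\mathcal K_{i-1}$. Hence
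\[
\tr\bigl(\ad\theta\circ(\ad\beta+\db\dot g)\bigr)=0 .
\]
The integral of $\tr(\ad\theta\circ\db\dot g)$ is a sum of residues at $D$. These vanish, because $\dot g$ preserves the flags. Thus $\int(\theta,\beta)=0$ for every $\beta$, and $\theta_{q_0}=0$ by \eqref{eq:cohom}. The identity theorem finishes the proof.
\end{proof}

\begin{lemma}\label{lem:roots}
Let $\g$ be simple, and take a noncentral element of a maximal torus of $G$ or a nonzero element of a Cartan subalgebra of $\g_\C$. The roots that are nontrivial on it span the dual of the Cartan subalgebra.
\end{lemma}
\begin{proof}
The sum of their root spaces is stable under the centralizer of the element, so it generates a nonzero ideal, which is $\g_\C$. An element of the Cartan subalgebra on which all these roots vanish is therefore central.
\end{proof}

\subsection{Moving a node}
Translation by a multiple of $dF$ commutes with the flow of each $H_\mu$. So it cannot change the eigenvalues of the linearized flow at a fixed point. The next proof finds fixed points at which these eigenvalues can be computed.

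\begin{proposition}\label{prop:node}
Let $G$ be simple. If a function $F$ as in Lemma \ref{lem:integral} exists, then $d<\dim G$.
\end{proposition}
\begin{proof}
Suppose that $d\ge\dim G$.

\emph{Step 1: two Higgs fields.}
Write $\cS_q=\bigoplus\cO(k_i)$. By \eqref{eq:cohom}, $k_i\ge-1$ and $d=\sum(k_i+1)$. If no $k_i$ were positive, all of them would be zero. The Higgs fields would then span every fiber, and \eqref{eq:F} would give $dF=0$. So some $k_i$ is positive for every $q$ in the domain of $F$.

Choose an affine coordinate $z$ with $\infty\notin D$, and write Higgs fields as $\theta(z)\,dz$. On a smaller open set, $h^0(\cS_q(-\infty))$ is constant and positive. Choose a nowhere zero holomorphic family of sections $\psi_q$ of $\cS_q(-\infty)$. By Lemma \ref{lem:nilpotent}, we can fix $q$ so that neither $\varphi=dF(q)$ nor $\psi=\psi_q$ is everywhere nilpotent. We drop $q$ from the notation.

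We have $\cP=\bigoplus\cO(-2-k_i)$. By \eqref{eq:F}, $\varphi$ is orthogonal to the summands of $\cS$ with $k_i\ge0$. So it takes values in the sum of the summands $\cO(-1)$ of $\cP$. A basis $\sigma_1,\dots,\sigma_n$ of $H^0(\cP(\infty))$ is a frame of this subbundle over $\C$. Thus $\varphi(z)=\sum a_i(z)\sigma_i(z)$, where the $a_i$ are rational functions, holomorphic on $\C\setminus D$. For $w\in\C\setminus D$, put
\begin{equation}\label{eq:sw}
s_w(z)=\frac{\sum_ia_i(w)\sigma_i(z)}{z-w}.
\end{equation}
This is a section of $\cP$ on $\PP\setminus\{w\}$ with polar part $\varphi(w)/(z-w)$.

\emph{Step 2: a line of fixed points.}
Let $\chi$ be a cutoff that equals $1$ near $w$ and is supported in a small disc, and put $\mu=-\db\chi/(z-w)$. By Cauchy's formula, $H_\mu$ is a constant multiple of $(\theta(w),\theta(w))$, and does not depend on $\chi$. For $c\in\C$, consider the Higgs field
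\[
\theta_c=(z-w)\psi+c\varphi .
\]
Since $\theta_0(w)=0$, the point $(q,\theta_0)$ is a critical point of $H_\mu$. Let $\Lambda_w$ be the linearization of the Hamiltonian vector field there.

Translation by $c\,dF$ is a symplectic automorphism of the cotangent bundle, and it preserves $H_\mu$ by \eqref{eq:F}. Hence $(q,\theta_c)$ is also a zero of the vector field, and
\begin{equation}\label{eq:conj}
\text{the linearization at $(q,\theta_c)$ is conjugate to $\Lambda_w$ for every $c$.}
\end{equation}

By \eqref{eq:flow}, $(\mu\theta_c,0)$ is therefore a gauge vector. Since $H^0(\cP)=0$, the only smooth solution of $\db u=\mu\theta_c$ is
\[
u_c=c\,s_w-\frac{\chi\,\theta_c}{z-w}.
\]
So $[\theta_c,u_c]=0$, and $c\,[\theta_c,s_w]=0$ for all $c$. It follows that $s_w$ commutes with both $\varphi$ and $\psi$. Taking the polar part at $w$, and letting $w$ vary, gives $[\varphi,\psi]=0$.

\emph{Step 3: eigenvalues from nodes.}
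At a general point, the semisimple parts of $\varphi$ and $\psi$ are nonzero elements of one Cartan subalgebra. By Lemma \ref{lem:roots}, some root is nonzero on both. Choose a disc $\Delta\subset\C\setminus D$ over which $\cP$ splits holomorphically into the joint generalized eigenspaces of $\ad\varphi$ and $\ad\psi$. After shrinking $\Delta$, there is a summand $\mathcal Q$ on which their respective eigenvalues $\lambda(z)$ and $\nu(z)$ are nowhere zero. The operator $\ad s_w(z)$ preserves $\mathcal Q_z$.

Fix distinct points $w,z_0\in\Delta$, take $\chi$ to vanish near $z_0$, and put
\[
c=-(z_0-w)\,\nu(z_0)/\lambda(z_0)\ne0 .
\]
The eigenvalue $(z-w)\nu+c\lambda$ of $\ad\theta_c$ on $\mathcal Q$ then vanishes at $z_0$, but not at $w$. We claim that if $\kappa$ is an eigenvalue of $\ad s_w(z_0)$ on $\mathcal Q_{z_0}$, then $c\kappa$ is an eigenvalue of $\Lambda_w$.

The three operators commute, so there is a common eigenvector $e\in\mathcal Q_{z_0}$ with $[s_w(z_0),e]=\kappa e$. It satisfies $[\theta_c(z_0),e]=0$. Let $v$ be a section of $\cP$, supported in a small disc around $z_0$, that is smooth off $z_0$ and meromorphic near $z_0$ with polar part $e/(z-z_0)$. Both entries of
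\[
\Xi_e=(\db v,[\theta_c,v]),
\]
computed off $z_0$, extend smoothly across $z_0$. They solve the linearized equation. Modulo gauge vectors, $\Xi_e$ depends only on $e$, and linearly.

This tangent vector is nonzero. Otherwise, subtracting a smooth section from $v$ would give a global meromorphic section of $\cP$ that commutes with $\theta_c$ and has polar part $e/(z-z_0)$. But $\ad\theta_c$ is invertible on $\mathcal Q$ at a general point. So the $\mathcal Q$-component of that section would vanish, contradicting $e\ne0$.

Subtract from \eqref{eq:flow} the gauge vector field of the fixed section $u_c$. The result,
\[
(a,\theta)\longmapsto\bigl(\mu\theta-\db_au_c,\,-[\theta,u_c]\bigr),
\]
has the same projection to $T^*\cB$ and vanishes at our point. Its derivative there is
\[
(\delta a,\delta\theta)\longmapsto\bigl(\mu\,\delta\theta+[u_c,\delta a],\,[u_c,\delta\theta]\bigr).
\]
On the support of $v$ we have $\mu=0$, and $u_c=c\,s_w$ is holomorphic and commutes with $\theta_c$. So the derivative sends $\Xi_e$ to $(\db[u_c,v],[\theta_c,[u_c,v]])$, which represents $c\kappa\,\Xi_e$. The claim now follows from \eqref{eq:conj}.

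\emph{Step 4: the contradiction.}
Let $m(w,z)$ be $(z-w)$ times the mean of the eigenvalues of $\ad s_w(z)$ on $\mathcal Q_z$. By \eqref{eq:sw}, this function is holomorphic on $\Delta\times\Delta$ and rational in $w$ for fixed $z$. It satisfies $m(w,w)=\lambda(w)$.

By Step 3, the number
\[
\frac{c\,m(w,z_0)}{z_0-w}=-\frac{\nu(z_0)\,m(w,z_0)}{\lambda(z_0)}
\]
is a mean of $\rk\mathcal Q$ eigenvalues of $\Lambda_w$. For fixed $w$, it therefore takes only finitely many values. The right side is holomorphic in $z_0\in\Delta$, so it is constant. Evaluating at $z_0=w$ gives
\[
\nu(w)=\frac{\nu(z_0)\,m(w,z_0)}{\lambda(z_0)}\qquad(w,z_0\in\Delta).
\]
Now fix $z_0$. The identity shows that $\nu$ is a rational function.

By analytic continuation, $\nu\,dz$ is an eigenvalue of $\ad\psi$ at every point of $\Sigma$. Its modulus is bounded by a constant times the unitary norm of $\psi$, so it is square-integrable. A square-integrable rational one-form on $\PP$ is holomorphic, and hence zero. This contradicts the choice of $\mathcal Q$.
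\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Part \textnormal{(i)}.}
By \eqref{eq:dim}, the hypothesis says that $d\ge\dim G$. Lemma \ref{lem:integral} and Proposition \ref{prop:node} show that $\Gamma$ is ergodic. By Lemma \ref{lem:torus}(2), a function invariant under a power of each Dehn twist is invariant under $\Gamma$.

\emph{Part \textnormal{(ii)}.}
The product is the space $M$ for the product group. Simplicity was not used before Lemma \ref{lem:roots}. So if the action is not ergodic, Lemma \ref{lem:integral} gives a function $F$ on a product of charts. Its restriction to a suitable slice parallel to one factor is nonconstant and satisfies \eqref{eq:F} for that factor. This contradicts Proposition \ref{prop:node}. Ergodicity on $M\times M$ is weak mixing.

\emph{Part \textnormal{(iii)}.}
The dimension of a conjugacy class is the number of roots that are nontrivial on a representative. By Lemma \ref{lem:roots}, a noncentral class has dimension at least $2\rk G$. Since $\dim G=(h+1)\rk G$, any $2h+2$ noncentral classes give \eqref{eq:bound}. The exceptional groups are treated in the table of Section \ref{sec:examples}.
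\end{proof}

\section{The one-point criterion}\label{sec:criterion}

Let $\cD_\rho\subset T_\rho M$ be the sum, over all simple closed curves, of the tangent spaces to the orbits $T_x*\rho$. It is spanned by the Hamiltonian vector fields of the functions $f(\rho(\gamma))$. So condition (b) says that $\cD_\rho=T_\rho M$ for some $\rho$. By analyticity, the rank of $\cD$ takes its largest value on a conull open set $M'$. Both $\cD$ and $M'$ are $\Gamma$-invariant.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
An ergodic action that preserves a measure of full support has dense orbits. If the action is not ergodic, the two open sets of Proposition \ref{prop:hyper} exclude a dense orbit. Thus (a) and (c) are equivalent.

\emph{Step 1: \textnormal{(a)} implies \textnormal{(b)}.}
Suppose that $\cD$ has rank less than $2d$ everywhere. Fix $\gamma$, and use the notation $T,S,m$ from the proof of Lemma \ref{lem:torus}. For almost every $\rho$, the element $t=x^m$ generates a dense subgroup of $T/S$. The differential of $\tau_\gamma^{\pm mn}$ at $\rho$ differs from that of the fixed element $t^n\in T$ by a map with values tangent to the torus orbit. Those values lie in $\cD$. So $t^n$ carries $\cD_\rho$ into $\cD_{t^n*\rho}$ for all $n$.

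By continuity, every $t'\in T$ carries $\cD_\rho$ into $\cD_{t'*\rho}$ whenever $t'*\rho\in M'$. Comparing differentials in the same way, each map $\Phi_\gamma(c,\cdot)$ preserves $\cD$ almost everywhere. By the chain rule, $\partial_c\Phi_\bg$ takes values in $\cD$ for almost every $(c,\rho)$. Hence $k<2d$, and $\Gamma$ is not ergodic by Proposition \ref{prop:semialg}.

\emph{Step 2: complexifying the hypersurface.}
For the converse, suppose that $\Gamma$ is not ergodic. Take $\rho_0\in Z$ and the connected complexification $X$ of Section \ref{sec:model}. Let $t$ range over a small polydisc of markings, obtained by moving all the punctures. Lemma \ref{lem:chart} gives submersions $q_t:X\to\C^d$, holomorphic in $t$. Near $\rho_0$, put
\[
Y_t=q_t^{-1}\bigl(q_t(Z)\bigr).
\]
This is a real hypersurface in $X$. We claim that it does not depend on $t$.

Let $\rho'\in Y_t$, and let $\rho\in Z$ be the point with $q_t(\rho)=q_t(\rho')$. The two connections define isomorphic holomorphic bundles for the marking $t$. So a small gauge transformation, holomorphic near $D$, carries $\nabla_{\rho'}$ to $\nabla_\rho+\theta$. The form $\theta$ is holomorphic, and it is a Higgs field because $\nabla\cP\subset\cS$.

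Now change the marking by a Beltrami differential $\epsilon\mu$. To first order, the $(0,1)$-parts of $\nabla_\rho+\theta$ and $\nabla_\rho$ differ by $-\epsilon\mu\theta$. By \eqref{eq:kernel}, the class of $\mu\theta$ lies in the complex tangent hyperplane of $Z$. So the image of $\rho'$ stays on the image of $Z$ to first order. Thus the $t$-directions are everywhere tangent to the hypersurface $\bigcup_t\{t\}\times Y_t$, which proves the claim.

\emph{Step 3: \textnormal{(b)} implies \textnormal{(a)}.}
By Step 2, all the holomorphic subbundles $\ker dq_t\subset TX$ are tangent to one real hypersurface. The set where they fail to span $TX$ is complex analytic and contains this hypersurface, so it is all of $X$.

At a point $\rho\in M$ near $\rho_0$, we have $\ker dq_t=H^{1,0}_t$. These Lagrangian subspaces therefore do not span $H_\rho\otimes\C$. Taking $\omega$-orthogonals, they contain a common nonzero class $\varphi$. By Lemma \ref{lem:variation} and the connectedness of Teichm\"uller space, $\varphi$ has type $(1,0)$ for every marking.

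The Hodge norm of $c=\varphi+\bar\varphi$ is then given by the cup product of $\varphi$ with $\bar\varphi$, and is the same for all markings. For every twisting vector $X_\eta$, we have $|\omega(c,X_\eta)|\le\|c\|\,\|X_\eta\|$. By \eqref{eq:twist}, $\omega(c,X_\eta)=0$. So $\cD_\rho\ne T_\rho M$ on an open set, and by analyticity on all of $M$. Hence (b) fails.
\end{proof}

\section{Exceptional groups and an obstruction}\label{sec:examples}

We make the bound explicit for the exceptional groups, give a singular example, and show that some bound is needed.

\subsection{The number of punctures}
The centralizer of a noncentral element is a proper connected subgroup of maximal rank. The classification of Borel and de Siebenthal \cite{BdS} gives the largest such subgroup, up to isogeny. The last column is the number of noncentral classes that guarantees \eqref{eq:bound}.
\begin{center}
\begin{tabular}{ccccc}
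\toprule
$G$ & $\dim G$ & Largest centralizer & Least $\dim\cC$ & Classes needed\\
\midrule
$G_2$ & $14$ & $\mathrm{SU}(3)$ & $6$ & $10$\\
$F_4$ & $52$ & $\mathrm{Spin}(9)$ & $16$ & $13$\\
$E_6$ & $78$ & $\mathrm{Spin}(10)\times\mathrm U(1)$ & $32$ & $10$\\
$E_7$ & $133$ & $E_6\times\mathrm U(1)$ & $54$ & $10$\\
$E_8$ & $248$ & $E_7\times\mathrm{SU}(2)$ & $112$ & $9$\\
\bottomrule
\end{tabular}
\end{center}

For example, $G_2$ has a class $\cC\cong S^6$ of elements of order three. The element attached to a unit vector $v\in\R^7$ has centralizer $\mathrm{Stab}(v)\cong\mathrm{SU}(3)$, and its inverse is attached to $-v$. This class is a vertex of the alcove, so it cannot be deformed without changing its centralizer.

Take $b=10$ and $\cC_j=\cC$ for all $j$. A general tuple $(g_1,g_1^{-1},\dots,g_5,g_5^{-1})$ has trivial centralizer, because three general vectors generate the octonions. So \eqref{hyp} holds, and $\dim M=60-28=32\ge2\dim G_2$. By Theorem \ref{thm:main}, the action on $M$ is weakly mixing.

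\subsection{The obstruction below the bound}
Let $G$ be simple of rank at least two. Choose $A_1,A_2$ in general position, put $A_3=(A_1A_2)^{-1}$, and let the other $A_j$ be the identity. The classes of this tuple satisfy \eqref{hyp}, and
\[
\sum_j\dim\cC_j=\frac{3h}{h+1}\dim G,\qquad \dim M=\dim G-3\rk G>0 .
\]
The group $\Gamma$ acts through the pure mapping class group of a sphere with three punctures, which is trivial. So the action is not ergodic. Since $h$ is unbounded, no constant smaller than $3$ can replace $4$ in \eqref{eq:bound} for all groups.

\begin{remark}
The proof of Proposition \ref{prop:node} uses the bound only to ensure that the Higgs fields either span every fiber or include a nonzero one that vanishes at a point. If $d<\dim G$, the general bundle $\cS$ may be a sum of copies of $\cO$ and $\cO(-1)$, and the argument gives nothing. Every sphere with four punctures has $d<\dim G$. In this range, Theorem \ref{thm:criterion} reduces each case to a rank condition, which we have not evaluated in general.
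\end{remark}

\end{document}
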